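\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dT}{d_{\mathcal{T}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Sharp H\"older Stability of Teichm\"uller Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two Teichm\"uller geodesic segments in genus $g\ge 2$ whose endpoints are thick and $\epsilon$-close remain $C\epsilon^{2/(2g-1)}$-close, however long they are and however far they go into the thin part. The bound improves exponentially with the time spent in the thick part. For $g\ge 3$ the exponent is optimal, so geodesics are not even locally Lipschitz functions of their endpoints. The proof gives a comparison of period coordinates with Teichm\"uller distance that is uniform over all of moduli space, and a Lipschitz converse on strongly stable leaves.
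\end{abstract}

\tableofcontents

\section{Introduction and Statement of Main Results}

\subsection{Preliminaries}

Let $\TT_g$ be the Teichm\"uller space of closed surfaces of genus $g\geq 2$, with the Teichm\"uller distance $\dT$. Any two of its points lie on a unique geodesic, and one would like to know how that geodesic moves when the points do. In nonpositive curvature, moving the endpoints by $\epsilon$ moves the whole segment by at most $\epsilon$. In a CAT($-1$) space the displacement also decays exponentially away from the ends. Masur showed that $\TT_g$ is not nonpositively curved in this sense \cite{M75}.

There are two partial substitutes. Call a surface \emph{$\delta$-thick} if it has no closed hyperbolic geodesic shorter than $\delta$. Rafi proved that segments whose endpoints are thick and a bounded distance apart stay a bounded distance apart \cite[Theorem 7.1]{Rafi}. This holds for all such segments, but the bound does not shrink when the endpoints approach each other. On the dynamical side, the geodesic flow contracts stable leaves exponentially along orbits that spend a definite fraction of their time in a compact set \cite{Forni,ABEM,F2}. These estimates use the Hodge norm or period coordinates, and Frankel's H\"older comparison \cite{F1} converts period coordinates into Teichm\"uller distance over a compact set. Neither substitute says whether a long segment, lying mostly in the thin part, moves only slightly when its endpoints do.

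We write $QD(\TT_g)$ for the space of nonzero holomorphic quadratic differentials and $\pr$ for its projection to $\TT_g$. A differential $q$ gives a flat metric with cone points at its zeros, and local coordinates $x+iy$ in which $q=(dx+i\,dy)^2$. The flow $g_t$ replaces these by $e^tx+ie^{-t}y$, and $t\mapsto\pr(g_tq)$ is a unit speed geodesic. The \emph{principal stratum} consists of the differentials whose $4g-4$ zeros are simple. There, periods of saddle connections are local coordinates.

\subsection{The Main Theorems}

Throughout the paper,
$$\alpha=\frac{2}{2g-1}.$$

\begin{theorem}\label{ThmMain}
For $g\ge2$ and $\delta>0$ there are constants $C,\kappa>0$ with the following property. Let $\gamma,\gamma'$ be unit speed geodesics in $\TT_g$ and let $T,T'>0$. Suppose that $\gamma(0)$ and $\gamma(T)$ are $\delta$-thick, and that
$$\dT(\gamma(0),\gamma'(0))\le\epsilon,\qquad \dT(\gamma(T),\gamma'(T'))\le\epsilon,\qquad 0<\epsilon\le1.$$
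Then
\begin{equation}\label{EqMain1}
\dT(\gamma(t),\gamma'(t))\le C\epsilon^\alpha\qquad(0\le t\le T).
\end{equation}
Moreover, let $\tau(t)$ be the smaller of the amounts of time that $\gamma$ spends in the $\delta$-thick part during $[0,t]$ and during $[t,T]$. There is a number $t_*$ with $|t_*|\le C\epsilon$ such that
\begin{equation}\label{EqMain2}
\dT(\gamma(t),\gamma'(t+t_*))\le C\epsilon^\alpha e^{-\kappa\tau(t)}\qquad(0\le t\le T).
\end{equation}
\end{theorem}

No recurrence is assumed, and the point $\gamma(t)$ may be arbitrarily thin. One might expect the power $\alpha$ to be an artifact of passing through period coordinates, since they do not appear in the statement. It is not.

\begin{theorem}\label{ThmSharp}
Let $g\ge3$ and $T>0$. There are a compact set $K\subset\TT_g$, a time $t\in(0,T)$ and a constant $c>0$ such that, for arbitrarily small $\epsilon$, there are unit speed geodesics $\gamma,\gamma':[0,T]\to K$ whose corresponding endpoints are within $\epsilon$ of each other, while
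$$\dT\big(\gamma(t),\gamma'([0,T])\big)\ge c\left(\frac{\epsilon}{\log(1/\epsilon)}\right)^{\alpha}.$$
\end{theorem}

Thus $\alpha$ cannot be increased. In particular, convexity of the distance between geodesics fails by an unbounded factor, even for short segments in a fixed compact set.

There is a version of Theorem \ref{ThmMain} for rays. Frankel asked in \cite{F1} whether his comparison has a converse on strongly stable leaves, and we obtain one with exponent $1$. Here $d_{\mathrm{Euclidean}}$ is the path metric that he defines using period coordinates.

\begin{theorem}\label{ThmRays}
Let $q,q'$ be unit area differentials with the same vertical measured foliation. Suppose that $\pr(q)$ is $\delta$-thick and $\dT(\pr(q),\pr(q'))\le\epsilon\le1$. Then $d_{\mathrm{Euclidean}}(q,q')\le C\epsilon$, and
$$\dT(\pr(g_tq),\pr(g_tq'))\le C\epsilon^\alpha e^{-\kappa\tau(t)}\qquad(t\ge0),$$
where $\tau(t)$ is the time that the first ray spends in the $\delta$-thick part during $[0,t]$. The constants $C,\kappa>0$ depend only on $g$ and $\delta$, and not on the foliation.
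\end{theorem}

To reach the thin part we need a comparison with period coordinates that involves no compact set. Let $\ell(q)$ be the length of the shortest essential closed curve in the flat metric. For a tangent vector $c$ to the principal stratum, let $c(\sigma)$ be the derivative of the period of the saddle connection $\sigma$. Define the \emph{systolic norm}
$$\|c\|_q=\sup_\sigma\frac{|c(\sigma)|}{\max(|\sigma|,\ell(q))},$$
where $|\sigma|$ is the flat length. This is the norm of Avila, Gou\"ezel and Yoccoz \cite{AGY}, truncated so that it does not blow up when zeros collide.

\begin{theorem}\label{ThmCompare}
Let $q_s$, $0\le s\le1$, be a smooth path in the principal stratum with $\|\dot q_s\|_{q_s}\le\epsilon$. Then $\dT(\pr(q_0),\pr(q_1))\le C\max(\epsilon,\epsilon^\alpha)$, where $C$ depends only on $g$.
\end{theorem}

REMARK: Kahn and Wright \cite{KW} compare the Hodge and Teichm\"uller norms, and Su and Zhang \cite{SZ} do the same for the norm of \cite{AGY}. Their two-sided bounds degenerate with the shortest saddle connection. Kahn and Wright suggest that geometric theorems such as Rafi's might be derived from dynamical hyperbolicity. Our proof does this: it does not use \cite{Rafi} or curve complexes, and the case $\epsilon=1$ of (\ref{EqMain1}) is the fellow traveling theorem. The examples in \cite{Rafi} show that thickness of the endpoints cannot be dropped. Theorem \ref{ThmRays} gives a rate, for recurrent rays, in Masur's theorem on asymptotic rays \cite{M80}.

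REMARK: A finite cover branched over all marked points embeds $\TT_{g,n}$ isometrically in some $\TT_{g'}$ with $g'\geq 2$, and takes thick parts into thick parts. So Theorem \ref{ThmMain} holds in every $\TT_{g,n}$, with exponent $2/(2g'-1)$. We do not determine the optimal exponent when there are marked points or when $g=2$.

\section{Sketch of Proof}

Join the two geodesics by a family of geodesics in the principal stratum. The derivative of the family has a stable part and an unstable part. In the systolic norm the first cannot grow in forward time, and the second cannot grow in backward time. So it suffices to bound the stable part at the start, bound the unstable part at the end, and apply Theorem \ref{ThmCompare} at each time in between.

Theorem \ref{ThmCompare} is proved in section 4. We move each point of the surface with the average velocity of the zeros near it. This gives a quasiconformal map outside small disks. A length-area argument shows that these disks matter only through the mass that a holomorphic quadratic differential can place on them. That mass is the source of the exponent $\alpha$.

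The bounds at the two ends are proved in section 5. Hodge theory gives them in the Hodge norm, but this norm hardly sees the translation of a tight cluster of zeros. The missing term is a logarithm, which appears with different weights at the two ends, and a linear combination of two closed forms cancels it. Section 6 adds the exponential decay and proves Theorems \ref{ThmMain} and \ref{ThmRays}.

For Theorem \ref{ThmSharp} we split a zero of order $4g-4$ in two different ways. A dimension count shows that the two clusters can be chosen so that they are almost invisible to the conformal structure, relative to each other, at times $0$ and $T$. Appendix A shows that they cannot be invisible at all times.

\section{Flat Metrics and Period Coordinates}

Until section 7, $q$ is a differential in the principal stratum on a surface $X$, and $\Sigma$ is its set of zeros. Distances on $X$ are flat distances, $r(z)$ is the distance from $z$ to $\Sigma$, and $\ell=\ell(q)$. The universal cover $\tilde X$ is CAT(0), and balls $B(p,\rho)\subset X$ with $\rho\le\ell/2$ are embedded disks. The letter $C$ denotes constants that depend only on $g$, and also on $\delta$ when thickness is assumed.

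We call $q$ \emph{thick} if it has unit area and $X$ is $\delta$-thick. By Mumford's compactness criterion, a thick $q$ has $\ell\ge1/C$ and diameter at most $C$.

\subsection{Neighborhoods of the Zeros}

\begin{lemma}\label{LemMass}
Let $p\in\Sigma$ and $0<\rho<R\le\ell/2$. Let $w$ be a Riemann map from $B(p,R)$ to the unit disk with $w(p)=0$. Then $|w|\le4(\rho/R)^{\alpha/2}$ on $B(p,\rho)$. Consequently, for every holomorphic quadratic differential $\phi$ on $X$ and every $x>0$,
$$\int_{\{r\le x\ell\}}|\phi|\le Cx^\alpha\int_X|\phi|.$$
\end{lemma}

Proof: The circle of radius $u$ about $p$ has length at most $(4g-2)\pi u$. So the annulus between the two balls has modulus at least $\log(R/\rho)/((4g-2)\pi)$. By Gr\"otzsch's theorem, this modulus is at most $\frac1{2\pi}\log(4/|w(z)|)$ for every $z\in B(p,\rho)$. This gives the first claim. By subharmonicity, $\int_{|w|\le a}|\phi|\le a^2\int_{|w|<1}|\phi|$. Take $R=\ell/2$ and sum over the zeros. $\Box$

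\begin{lemma}\label{LemCover}
Given $\Lambda\ge1$ and $\rho_0>0$, there are a radius $\rho\in[2\rho_0,C_\Lambda\rho_0]$ and zeros $p_j$ such that the balls $B(p_j,\Lambda\rho)$ are disjoint and the balls $B(p_j,\rho)$ cover $\{r\le\rho_0\}$.
\end{lemma}

Proof: Start with all the zeros and $\rho=2\rho_0$. If two of the larger balls meet, discard one center and multiply $\rho$ by $2\Lambda+1$. This happens fewer than $4g-4$ times. $\Box$

\subsection{The Hodge Norm}

Let $\hat X$ be the double cover of $X$ on which $q$ is the square of a holomorphic form $\omega=dx+i\,dy$. A form or class on $\hat X$ is \emph{odd} if the deck involution negates it. The tangent space to the principal stratum is $H^1_{odd}(\hat X;\cc)$. We write its elements as $c=\xi+i\eta$, with $\xi,\eta$ real. An odd function vanishes on $\Sigma$, so $c$ can be integrated over a lift of any arc $\sigma$ joining two zeros. This integral is $c(\sigma)$.

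The Hodge norm $\|c\|_H$ is the least $L^2$ norm of a closed form representing $c$. The Hodge star satisfies $*dx=dy$ and $*dy=-dx$. Put $J(c)=D\pr(c)$, and let $\|J(c)\|$ be its Teichm\"uller norm. If a bounded Beltrami differential $\mu$ represents $J(c)$, then
\begin{equation}\label{EqPairing}
\int_{\hat X}c\wedge\beta=\int_{\hat X}\mu\omega\wedge\beta\qquad\text{for all odd holomorphic forms }\beta.
\end{equation}
Indeed, represent $c$ by a closed odd form $\theta$ vanishing near $\Sigma$. Then $\theta^{0,1}/\omega$ represents $J(c)$, and $\omega\beta$ descends to a holomorphic quadratic differential on $X$. See \cite{KW}. Thus the antiholomorphic part of $c$ is the orthogonal projection of $\mu\omega$. In unit area this gives
\begin{equation}\label{EqKW}
\|\eta-*\xi\|_H\le C\|J(c)\|.
\end{equation}

The flow carries $c$ to $c_t=\xi_t+i\eta_t$, where $\xi_t=e^t\xi$ and $\eta_t=e^{-t}\eta$. A norm of a class with subscript $t$ is always taken at $g_tq$. In time $t\ge0$, flat lengths and $L^2$ norms of one-forms change by a factor between $e^{-t}$ and $e^t$. Therefore:
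\begin{equation}\label{EqMono}
\text{in both norms, $\|\xi_t\|$ is nondecreasing and $\|\eta_t\|$ is nonincreasing in $t$.}
\end{equation}
The analogous fact for the untruncated norm is used in \cite{AGY}.

The plane spanned by $dx$ and $dy$ and its orthogonal complement are invariant under $*$ and under the flow. We need Frankel's uniform version of Forni's spectral gap \cite[Theorems 1.2 and 1.3]{F3}. It says that for a fixed real class $\beta\neq0$ in the complement, along a unit area orbit in the principal stratum,
\begin{equation}\label{EqGap}
\left|\frac{d}{dt}\log\|\beta\|_{H,\,g_tq}\right|\le1-c_g\,\ell(g_tq)^2,\qquad c_g>0.
\end{equation}

\subsection{Voronoi Cells}\label{SecVoronoi}

Let $q$ be thick. The Voronoi cells of the zeros in $\tilde X$ are convex polygons of bounded diameter (compare \cite{MS91}). So a geodesic of length $L$ passes through at most $C(1+L)$ of them.

For a closed odd form $\psi$, let $U_\psi(z)$ be the integral of $\psi$ along the lifted segment from a nearest zero to $z\in\hat X$. Within each cell, $dU_\psi=\psi$. On passing to another cell, $U_\psi$ jumps by $\psi(\sigma')$, where $\sigma'$ is a saddle connection of bounded length joining the two nearest zeros. Since $U_\psi$ vanishes on $\Sigma$, the period $\psi(\sigma)$ of any saddle connection is minus the sum of the jumps along it.

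\section{Building the Map}

In this section we prove Theorem \ref{ThmCompare}. No thickness is assumed.

\begin{lemma}\label{LemArcs}
Let $\sigma$ be an arc from a zero to a zero that consists of at most three straight segments and has no zero in its interior. Then $|c(\sigma)|\le C\|c\|_q(|\sigma|+\ell)$.
\end{lemma}

Proof: Lifts of the same zero to $\tilde X$ are at least $\ell$ apart. So a geodesic of length $L$ contains at most $C(1+L/\ell)$ zeros, and the saddle connections $\sigma_i$ in it satisfy
\begin{equation}\label{EqChain}
\sum|c(\sigma_i)|\le C\|c\|_q(L+\ell).
\end{equation}
By Gauss--Bonnet, a geodesic triangle in $\tilde X$ encloses no zero, since each zero has curvature $-\pi$. Hence two consecutive segments can be replaced by the geodesic joining their ends, lifted along the triangle, without changing the integral of a closed odd form.

Let the vertices of $\sigma$ be $p,z,w,p'$. Replace $z,w,p'$ by a geodesic, which consists of a segment $[z,p'']$ followed by saddle connections. Then replace $p,z,p''$ by a geodesic. Apply (\ref{EqChain}) to both. $\Box$

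Proof of Theorem \ref{ThmCompare}: By subdividing the path we may assume that $\epsilon$ is as small as we like, depending on $g$. Write $X_s=\pr(q_s)$ and $\ell=\ell(q_0)$. Applying (\ref{EqChain}) to a shortest closed curve shows that $\log\ell(q_s)$ is $C\epsilon$-Lipschitz. So $\ell/2\le\ell(q_s)\le2\ell$.

STEP 1: A VECTOR FIELD. The union of the surfaces $X_s\setminus\Sigma_s$ has local coordinates $(s,\zeta)$, where $\zeta$ is the integral of $\sqrt{q_s}$ along an arc from a zero. Coordinate changes have the form $\zeta\mapsto\pm\zeta+\Pi(s)$, where $\Pi$ is a period.

Fix $s$ and a point $z$, and put $r=r(z)$. In the universal cover, almost every $w\in B(z,r/2)$ has a unique nearest zero. Continue $\zeta$ along the segment from $w$ to that zero, and let $v(w)$ be the $s$-derivative of the position of the zero in this coordinate. Fix a smooth radial function $\chi\ge0$ of integral $1$, supported in the disk of radius $1/2$, and put
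$$V(z)=r^{-2}\int\chi\big((w-z)/r\big)\,v(w)\,dA(w).$$
Under a coordinate change, $v$ and $V$ both transform by $V\mapsto\pm V+\dot\Pi$. So $\dot\zeta=V$ is a well defined differential equation.

Take $\zeta$ based at any nearest zero to $z$. Lemma \ref{LemArcs} gives $|v(w)|\le C\epsilon(r+\ell)$. Since $r$ is $1$-Lipschitz, we get
\begin{equation}\label{EqV}
|V|\le C\epsilon(r+\ell),\qquad|\nabla V|\le C\epsilon(1+\ell/r).
\end{equation}
The field is measurable in $s$ and locally Lipschitz in $\zeta$, so it has a flow. By the first inequality, $|\dot r|\le C\epsilon(r+\ell)$ along trajectories. So for a suitable constant $A$, a trajectory starting at $z$ with $r(z)>A\epsilon\ell$ keeps $r\ge r(z)/2$, and exists until $s=1$.

The flow gives an embedding $f:\{r>A\epsilon\ell\}\to X_1$, compatible with the markings. By the second inequality in (\ref{EqV}), it is locally bi-Lipschitz with pointwise dilatation
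\begin{equation}\label{EqDil}
K_f(z)\le1+C\epsilon+C\epsilon\ell/r(z)\le C.
\end{equation}

STEP 2: THE MISSING DISKS. Choose $\Lambda$ with $4\Lambda^{-\alpha/2}\le1/4$ and apply Lemma \ref{LemCover} with $\rho_0=A\epsilon\ell$. Let $w$ be a Riemann map of $B_j=B(p_j,\Lambda\rho)$ centered at $p_j$. By Lemma \ref{LemMass}, $f$ is defined wherever $|w|>1/4$. Put
$$\Psi(w)=\left(\tfrac14+\tfrac12|w|\right)w/|w|\qquad(0<|w|\le1/2),$$
and let $\Psi$ be the identity elsewhere. On these punctured disks its dilatation is at most $1/|w|$. The map $F=f\circ\Psi$ embeds $X_0\setminus\{p_j\}$ in $X_1$.

Let $\phi$ be a holomorphic quadratic differential of unit area on $X_0$. The means of $|\phi|$ on the circles $|w|=\mathrm{const}$ increase with the radius, so
$$\int_{B_j}K_F|\phi|\le C\int_{B_j}|\phi|\le C\epsilon^\alpha.$$
Outside the balls we use (\ref{EqDil}) and Lemma \ref{LemMass}. Since $\alpha<1$,
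$$\int\min(1,\epsilon\ell/r)\,|\phi|=\int_0^1\left(\int_{\{r<\epsilon\ell/x\}}|\phi|\right)dx\le C\int_0^1(\epsilon/x)^\alpha dx\le C\epsilon^\alpha.$$
Altogether, $\int K_F|\phi|\le1+C\epsilon^\alpha$.

STEP 3: LENGTH AND AREA. Let $\Gamma$ be an essential simple closed curve. Take for $\phi$ its Jenkins--Strebel differential on $X_0$, which is a single cylinder of circumference $a$ and height $1/a$, with $\Ext_{X_0}(\Gamma)=a^2$. Take any conformal metric of unit area on $X_1$, and let $L$ be the infimal length of $\Gamma$ in it. The image under $F$ of almost every closed leaf has length at least $L$. Integrating over the leaves and using Cauchy--Schwarz gives $L/a\le(\int K_F|\phi|)^{1/2}$. Thus $\Ext_{X_1}(\Gamma)\le(1+C\epsilon^\alpha)\Ext_{X_0}(\Gamma)$. Kerckhoff's formula \cite{Ker},
$$\dT(X_0,X_1)=\frac12\log\sup_\Gamma\frac{\Ext_{X_1}(\Gamma)}{\Ext_{X_0}(\Gamma)},$$
completes the proof. $\Box$

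\section{Perturbing the Endpoints}

The purpose of this section is the following estimate, which is uniform as zeros collide and as $T\to\infty$.

\begin{proposition}\label{PropEnds}
Let $q$ be thick and let $c=\xi+i\eta$ be tangent to the unit area locus.
\begin{itemize}
\item[(a)] Suppose that $T>0$, that $g_Tq$ is thick, and that $\|J(c_0)\|,\|J(c_T)\|\le\epsilon$. Put $T_1=\min(1,T)$. Then the Hodge and systolic norms of $\eta_0$ and $\xi_T$ are at most $C\epsilon/T_1^2$.
\item[(b)] Suppose that $\xi=0$ and $\|J(c)\|\le\epsilon$. Then the Hodge and systolic norms of $\eta$ are at most $C\epsilon$.
\end{itemize}
\end{proposition}

\subsection{Periods Across Annuli}

A \emph{gap} at a zero $p$ is an interval $(\rho_1,\rho_2)$, with $0\le\rho_1<\rho_2\le\ell/2$, such that no zero has its distance from $p$ in the interval. Let $\nu(u)$ be a unit speed geodesic ray from $p$, lifted to $\hat X$. Let $\hat A$ be the component over the annulus $\{\rho_1<d(p,\cdot)<\rho_2\}$ that $\nu$ crosses, and let $v$ be its core curve, oriented counterclockwise.

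Geodesic rays from $p$ foliate $\hat A$. They are parametrized by an angle $\vartheta\in\rr/\Theta\mathbb{Z}$, where $\Theta\in[3\pi,C]$ depends only on the number of enclosed zeros. Arc length on the circle of radius $u$ is $ds=(u-u_\vartheta)\,d\vartheta$, where $u_\vartheta\le\rho_1$ is the distance from $p$ to the last zero on the ray.

\begin{lemma}\label{LemAnnulus}
Let $\theta$ be holomorphic on $\hat A$, with $L^2$ norm at most $E$. If $2\rho_1\le u_1\le u_2\le\rho_2/2$ and $u_1>0$, then $|\theta(v)|\le CE$ and
$$\int_{\nu[u_1,u_2]}\theta=\frac{\theta(v)}{i\Theta}\log\frac{u_2}{u_1}+O(E).$$
\end{lemma}

Proof: At radius $u\in[u_1,u_2]$ the annulus contains a Euclidean disk of radius $u/2$, so $|\theta|\le CE/u$. Hence $|\theta|$ has integral at most $CE$ on each of these circles. This bounds $\theta(v)$, and shows that all rays give the same integral up to $O(E)$. We may therefore average over $\vartheta$. As $\theta$ is holomorphic, $\theta(\partial_u)=-i\theta(\partial_s)$, so
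$$\int\theta(\partial_u)\,d\vartheta=-i\int\frac{\theta(\partial_s)}{u-u_\vartheta}\,ds=\frac{\theta(v)}{iu}+O(E\rho_1/u^2).$$
Integrate in $u$. $\Box$

Using Lemma \ref{LemMass}, fix a constant $r_0>0$ such that every thick $q$ has $r_0\le\ell/2$, and such that $\{r\le r_0\}$ carries at most half the mass of any holomorphic quadratic differential. At each zero choose a \emph{vertical} geodesic ray $\nu$.

\begin{lemma}\label{LemCriterion}
Let $q$ be thick. Let $\psi$ be a closed odd form, smooth off $\Sigma$, whose local primitives are continuous at $\Sigma$. Suppose that $\|\psi\|_{L^2}\le E$, and that $|\int_{\nu[u_1,u_2]}\psi|\le E$ for every gap with $\rho_2\le r_0$ and all $u_1,u_2$ as in Lemma \ref{LemAnnulus}. Then the class of $\psi$ has systolic norm at most $CE$.
\end{lemma}

Proof: Continue a primitive of $\psi$ along a path in $\hat X\setminus\Sigma$, and let $M(z)$ be its mean over the Euclidean disk of radius $r(z)/2$ about $z$. By the Poincar\'e inequality, $M$ changes by at most $CE(1+\int ds/r)$ along the path.

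Consider a gap with $\rho_2\le r_0$, and let $u\in[4\rho_1,\rho_2/4]$. By the trace inequality, $M(\nu(u))$ is within $CE$ of the mean of the primitive on $\nu[u,5u/4]$. So by hypothesis $M(\nu(u))$ varies by at most $CE$ over this range of $u$. The circles of these radii have $\int ds/r\le C$. Hence the same conclusion holds along every ray from $p$.

Now let $p$ be a nearest zero to $z$, and normalize the primitive to vanish at $p$. On the segment from $p$ to $z$ we have $r=u$, and $M\to0$ as $u\to0$. There are boundedly many maximal gaps at $p$. The corresponding intervals $[4\rho_1,\rho_2/4]$ cover $(0,r(z)]$, except for a set on which $\int du/u\le C$. Therefore $|M(z)|\le CE$.

If $z$ has two nearest zeros, this applies to both normalizations. So every jump of $U_\psi$ is at most $CE$. By section \ref{SecVoronoi}, $|\psi(\sigma)|\le CE(1+|\sigma|)$ for every saddle connection. $\Box$

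\subsection{The Main Estimate}

Proof of Proposition \ref{PropEnds}: We prove (a) first. Put $E=\epsilon/T_1$.

STEP 1: THE HODGE NORM. Since the area is preserved, we can write
\begin{equation}\label{EqSplit}
\xi=a\,dx+b\,dy+\xi',\qquad\eta=b'dx-a\,dy+\eta',
\end{equation}
with $\xi',\eta'$ orthogonal to $dx$ and $dy$. Apply (\ref{EqKW}) at times $0$ and $T$. The components in the plane of $dx,dy$ show that $a$, $b+b'$ and $e^{2T}b+e^{-2T}b'$ are $O(\epsilon)$. Hence $|b'|+e^{2T}|b|\le CE$. The other components give
$$\|\eta'_0\|_H\le\|\xi'_0\|_H+C\epsilon,\qquad\|\xi'_T\|_H\le\|\eta'_T\|_H+C\epsilon.$$
The flat systole is bounded below on $[0,T_1]$. So (\ref{EqGap}) and (\ref{EqMono}) give
$$\|\xi'_0\|_H\le e^{-T_1/C}\|\xi'_T\|_H,\qquad\|\eta'_T\|_H\le e^{-T_1/C}\|\eta'_0\|_H.$$
Combining these, $\|\eta'_0\|_H+\|\xi'_T\|_H\le CE$. By (\ref{EqMono}),
\begin{equation}\label{EqHodge}
\|\xi_t\|_H+\|\eta_t\|_H\le CE\qquad(0\le t\le T).
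\end{equation}

STEP 2: TWO REPRESENTATIVES. By duality and the choice of $r_0$, the vector $J(c_0)$ is represented by a smooth Beltrami differential $\mu$ supported in $\{r>r_0\}$, with $\|\mu\|_\infty\le3\epsilon$. Let $h$ be the harmonic form representing $c_0$. By (\ref{EqPairing}), $\mu\omega-h^{0,1}=\bar\partial f$ for an odd function $f$. Then $\theta_0=h+df$ is a closed odd form representing $c_0$. It is holomorphic on $\{r<r_0\}$. Since $\|df\|_{L^2}=\sqrt2\|\bar\partial f\|_{L^2}$, its $L^2$ norm is at most $CE$.

In the same way we get a form $\theta_T$ representing $c_T$, with the same properties in the flat structure of $g_Tq$. Identify the two surfaces by the Teichm\"uller map and set
$$\psi=\frac{e^{2T}\,\im\theta_0-e^T\,\im\theta_T}{e^{2T}-1}.$$
This form represents $\eta$. In the metric at time $0$, $\theta_T$ has $L^2$ norm at most $Ce^TE$. So $\|\psi\|_{L^2}\le CE/T_1$.

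STEP 3: CANCELLING THE LOGARITHM. Take a gap of $q$ with $\rho_2\le r_0$, and $u_1,u_2$ as in Lemma \ref{LemAnnulus}. Put $S=\log(u_2/u_1)$. That lemma gives
\begin{equation}\label{EqTime0}
\im\int_{\nu[u_1,u_2]}\theta_0=-\xi(v)S/\Theta+O(E).
\end{equation}
For $t\ge0$, the interval $(e^t\rho_1,e^{-t}\rho_2)$ is a gap of $g_tq$ if it is nonempty. Its annulus lies in the original one and has the same $v$ and $\Theta$. Because $\nu$ is vertical, it is still a geodesic at time $t$, and $\nu(u)$ is at distance $e^{-t}u$ from $p$.

At time $T$, the point $\nu(u)$ is at distance at least $e^{-T}u/2$ from all zeros. So $|\theta_T|\le CEe^T/u$ there, and the length element on $\nu$ is $e^{-T}du$. Thus the part of $\nu[u_1,u_2]$ with $u\le e^{2T}u_1$ contributes $O(ET)$ to the integral of $\theta_T$. Lemma \ref{LemAnnulus} applies at time $T$ to the rest. As $\re\theta_T(v)=e^T\xi(v)$, we get
\begin{equation}\label{EqTimeT}
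\im\int_{\nu[u_1,u_2]}\theta_T=-e^T\xi(v)\max(S-2T,0)/\Theta+O(E(1+T)).
\end{equation}
Put $t=\min(S/2,T)$. Then (\ref{EqTime0}) and (\ref{EqTimeT}) give
$$(1-e^{-2T})\int_{\nu[u_1,u_2]}\psi=-2t\,\xi(v)/\Theta+O(E).$$
At time $t$, the radii of the gap still have ratio at least $4$. Apply the bound on $\theta(v)$ in Lemma \ref{LemAnnulus} to the holomorphic form whose real part represents $\xi_t$. By (\ref{EqHodge}), $e^t|\xi(v)|\le CE$. So $t|\xi(v)|\le CE$, and the integral of $\psi$ is at most $CE/T_1$.

Lemma \ref{LemCriterion} now gives $\|\eta\|_q\le C\epsilon/T_1^2$. The bound on $\xi_T$ follows by reversing the geodesic. This proves (a).

In case (b), the Hodge bound is (\ref{EqKW}). Construct $\theta_0$ as in Step 2, with $E=\epsilon$. The main term of (\ref{EqTime0}) vanishes, so Lemma \ref{LemCriterion} applies to $\psi=\im\theta_0$. $\Box$

\section{Contraction and the Proof of Stability}

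\subsection{Contraction in the Systolic Norm}

\begin{lemma}\label{LemContract}
There is a constant $L_0\ge1$ such that, if $q$ and $g_Lq$ are thick and $L\ge L_0$, then every real class $\eta$ satisfies
$$\|\eta_L\|_{g_Lq}\le\tfrac12\|\eta\|_q+C\|\eta\|_H.$$
\end{lemma}

Proof: Put $N=\|\eta\|_q$ and $E=\|\eta\|_H$, and let $h$ be the harmonic representative of $\eta$. Take a small $\rho_0$ and apply Lemma \ref{LemCover} with $\Lambda=2$. This gives disjoint disks $D_j=B(p_j,\rho)$. Let $\hat Z\subset\hat X$ be the preimage of their complement. Until the last line, constants do not depend on $\rho_0$.

On $\hat Z$ we have $|h|\le CE/\rho_0$, and every jump of $U_h$ is at most $CN$. Two points in the same component of $\hat Z$ can be joined in $\hat Z$ by boundedly many geodesic segments of bounded length and arcs of boundary circles. To see this, use detours of bounded geodesics in $X$, and note that the monodromy of the cover over $X\setminus\bigcup D_j$ is determined by bounded generators of $\pi_1(X)$ and the circles. Such a path meets boundedly many jumps. So the oscillation of $U_h$ on each component is at most $C(N+E/\rho_0)$.

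Let $\sigma$ be a saddle connection, with length $|\sigma|_t$ at time $t$, that passes $n$ times through the disks. The jumps during one passage sum to at most $CN$. The jumps between consecutive passages sum to the increment of $U_h$ minus the integral of $h$. Hence
$$|\eta(\sigma)|\le C(n+1)(N+E/\rho_0)+CE|\sigma|_0/\rho_0.$$
At time $L$, each circle $\partial D_j$ has length at most $Ce^L\rho_0$. Cut it into at most $C(1+e^L\rho_0)$ arcs of length at most $1$. Since $g_Lq$ is thick, a lift of $\sigma$ to $\tilde X$ meets at most $C(1+|\sigma|_L)$ lifts of each arc. Lifts of the disks are convex, so $n\le C(1+|\sigma|_L)(1+e^L\rho_0)$. Using $|\sigma|_0\le e^L|\sigma|_L$, we obtain
$$\|\eta_L\|_{g_Lq}\le C(e^{-L}+\rho_0)N+CE/\rho_0.$$
Choose $\rho_0$ small and $L_0$ large. $\Box$

\begin{proposition}\label{PropDecay}
Let $q$ be thick, and let $\eta$ be a real class orthogonal to $dy$. Suppose that the orbit of $q$ spends time at least $\tau$ in the $\delta$-thick part during $[0,t]$. Then
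$$\|\eta_t\|_{g_tq}\le Ce^{-\kappa\tau}(\|\eta\|_q+\|\eta\|_H),$$
where $\kappa>0$ depends only on $g$ and $\delta$. The same holds in backward time for $\xi_t$, if $\xi$ is orthogonal to $dx$.
\end{proposition}

Proof: The component of $\eta$ along $dx$ decays like $e^{-2t}$, so assume that it is zero. Choose thick times $0=t_0<\dots<t_k\le t$, with gaps at least $L_0$ and $k\ge\tau/L_0-1$. By (\ref{EqGap}) and (\ref{EqMono}), $\|\eta_{t_j}\|_H$ decreases by a definite factor at each step. Lemma \ref{LemContract} then shows, by induction, that the systolic norm of $\eta_{t_j}$ decays exponentially in $j$. Use (\ref{EqMono}) between $t_k$ and $t$. $\Box$

\subsection{Segments and Rays}

We apply the preceding results with a smaller value of $\delta$, using the fact that points at bounded distance from a thick point are thick.

Proof of Theorem \ref{ThmMain}: By Teichm\"uller's theorem, the map
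$$\mathcal E(q,T)=(\pr(q),\pr(g_Tq))$$
is a homeomorphism from pairs with $q$ of unit area and $T>0$ to pairs of distinct points. It is real analytic on each stratum.

Along any path we have $|\dot T|\le\|\dot X\|+\|\dot Y\|$, where $(X,Y)=\mathcal E(q,T)$. In the principal stratum, with $c=\dot q$, we have $J(c_0)=\dot X$, and $J(c_T)$ differs from $\dot Y$ by a vector of norm $|\dot T|$. So Proposition \ref{PropEnds} shows that $\mathcal E$ is a local diffeomorphism there. The other strata have real codimension at least $2$. Therefore, in the Bers embedding, almost every small translate of a smooth path of distinct pairs lifts to a smooth path in the principal stratum.

CASE 1: $T\ge4$. Join the corresponding endpoints of $\gamma$ and $\gamma'$ by geodesics parametrized by $s\in[0,1]$. Translate this path slightly, and let $(q_s,T_s)$ be its lift. It is enough to prove uniform estimates for this family and then let the translation tend to $0$, passing to a subsequence so that the shifts $t_*$ converge.

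The endpoints are thick and move with speed at most $2\epsilon$, and $T_s\ge1$. By Proposition \ref{PropEnds}(a) and (\ref{EqMono}), the vector $c=\dot q_s$ has $\|c_t\|_{g_tq_s}\le C\epsilon$ for $0\le t\le T_s$. Changing $t$ by a bounded amount changes this norm by a bounded factor, so the bound holds for $0\le t\le T$. Theorem \ref{ThmCompare}, applied to the path $s\mapsto g_tq_s$, proves (\ref{EqMain1}).

It also shows that all geodesics of the family stay at bounded distance from $\gamma$. So they are thick whenever $\gamma$ is. With $a=a(s)$ as in (\ref{EqSplit}), write
$$c=a(dx-i\,dy)+c'.$$
The first term is $a$ times the generator of the flow, and $|a|\le C\epsilon$. Apply Proposition \ref{PropDecay} to the imaginary part of $c'$ forward from time $0$, and to its real part backward from time $T_s$. This gives $\|c'_t\|_{g_tq_s}\le C\epsilon e^{-\kappa\tau(t)}$.

Put $t_*(s)=-\int_0^sa$. In the derivative of the path $s\mapsto g_{t+t_*(s)}q_s$, the flow direction cancels. So its speed is at most $C\epsilon e^{-\kappa\tau(t)}$. Theorem \ref{ThmCompare} gives (\ref{EqMain2}), with $t_*=t_*(1)$ and with $\alpha\kappa$ in place of $\kappa$.

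CASE 2: $T<4$. Take $t_*=0$; only (\ref{EqMain1}) needs proof. Move $\gamma(0)$ into a fixed compact set by a mapping class. Extend $\gamma$ and $\gamma'$ to holomorphic Teichm\"uller disks, parametrized so that time $t$ corresponds to $w=\tanh t$. Let $G(w)$ be their difference in the Bers embedding. We claim that
$$|G(w)|\le CM\quad\text{for }|w|\le\tanh5,\qquad\text{where }M=\min(1,\epsilon/T^2)^\alpha.$$
This is clear if $\epsilon\ge T^2/16$. Otherwise, the family of Case 1 has $T_s\ge T/3$, and Proposition \ref{PropEnds}(a) gives $\|\dot q_s\|_{q_s}\le C\epsilon/T^2$. A bounded linear change of flat coordinates changes the systolic norm by a bounded factor. So the claim follows from Theorem \ref{ThmCompare}.

By Cauchy's estimate, $|G''|\le CM$ on $[0,\tanh T]$. At the two ends of this interval, $|G|\le C\epsilon$. Thus $|G|\le C\epsilon+CT^2M\le C\epsilon^\alpha$ on the interval. $\Box$

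Proof of Theorem \ref{ThmRays}: Approximate the vertical foliation of $q$ by a foliation $F$ with three-pronged singularities and no saddle connections. Every differential with vertical foliation proportional to $F$ is in the principal stratum. By \cite{HM}, there is exactly one such differential of unit area on each surface, and it depends continuously on the surface and on $F$.

Let $q_s$ be this differential along the geodesic from $\pr(q)$ to $\pr(q')$, and write its vertical foliation as $e^{A(s)}F$. A tangent vector to the manifold of such differentials has $\xi=a\,dx$, so it has the form $c=a(dx-i\,dy)+i\eta''$ with $\eta''$ orthogonal to $dy$. By (\ref{EqKW}), $|a|\le C\|J(c)\|$. By Proposition \ref{PropEnds}(b), both norms of $\eta''$ are at most $C\|J(c)\|$. In particular $\pr$ is a local diffeomorphism on this manifold, and $q_s$ is smooth.

Since $a=\dot A$, the path $g_{A(0)-A(s)}q_s$ has derivative given by $i\eta''$, and speed at most $C\epsilon$ in the systolic norm. The metric $d_{\mathrm{Euclidean}}$ is defined by periods of saddle connections of bounded length, so this path has Euclidean length at most $C\epsilon$. Now flow it by $g_t$. As in Case 1, we first use (\ref{EqMono}) and Theorem \ref{ThmCompare} to see that the rays stay a bounded distance apart. We then use Proposition \ref{PropDecay} and Theorem \ref{ThmCompare} to get the exponential bound.

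Finally, let $F$ tend to the vertical foliation of $q$. The ends of the path tend to $q$ and $q'$, because $A(0)-A(1)\to0$. $\Box$

\section{Optimality of the Exponent}

Let $g\ge3$, $m=4g-4$ and $N=m/2+1=2g-1$, so that $\alpha=2/N$. For $\lambda$ in the upper half-plane, a subscript $\lambda$ denotes the result of replacing flat coordinates $x+iy$ by $x+\lambda y$. With $\lambda(t)=ie^{-2t}$, the path $t\mapsto\pr(q_{\lambda(t)})$ is the geodesic $\pr(g_tq)$.

\subsection{Two Clusters}

Consider the differentials $P(z)dz^2$ on $\cc$, where
$$P(z)=z^m+a_2z^{m-2}+\dots+a_m.$$
We use three facts about them from \cite[section 4]{F1}; for the second, see also \cite[Theorem 2.2]{HKK}.
\begin{itemize}
\item[(i)] Where the roots are simple, the periods of a spanning tree of saddle connections are local holomorphic coordinates.
\item[(ii)] A complete simply connected half-translation surface with $m$ simple zeros is of this form. The coordinate $z$ is unique up to an $(m+2)$nd root of unity.
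\item[(iii)] Flat distances between roots depend continuously on $P$. A bound on these distances bounds the coefficients of $P$.
\end{itemize}

Let $\Delta$ be a strictly convex $m$-gon in the plane, up to translation. Attach a perpendicular half-strip to each side, and a sector at each vertex so that the total angle there is $3\pi$. By (ii) this defines a polynomial. For $\Delta$ in a small ball $\mathcal U$ of polygons, choose the polynomial $P_{\Delta,\lambda}$ of $\Delta_\lambda$ continuously, and call its coefficients $a_k(\Delta,\lambda)$. By (i), they are real analytic in $\Delta$ and holomorphic in $\lambda$.

Choose $\mathcal U$ so that $a_2(\Delta,i)\ne0$, no segment between vertices is horizontal, and no two such segments are parallel.

\begin{lemma}\label{LemVisible}
For every nonzero tangent vector to $\mathcal U$, the corresponding derivative $\dot a_2(\lambda)$ is not identically zero.
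\end{lemma}

Proof: See Appendix A. $\Box$

Fix $T>0$. The numbers $a_k(\Delta,\lambda(0))$ and $a_k(\Delta,\lambda(T))$, for $2\le k\le m/2$, define a smooth map $\mathcal U\to\cc^{m-2}$. But $\mathcal U$ has complex dimension $m-1$. So near a point of maximal rank there is an immersed curve in a fiber of this map. By Lemma \ref{LemVisible}, the holomorphic function $a_2(\Delta,\cdot)$ is not constant along the curve. We obtain two polygons $\Delta,\Delta'$ and a time $t_1\in(0,T)$ with
\begin{equation}\label{EqTwo}
\begin{aligned}
a_k(\Delta,\lambda(t))&=a_k(\Delta',\lambda(t))\qquad\text{for }t\in\{0,T\},\ 2\le k\le m/2,\\
a_2(\Delta,\lambda(t_1))&\ne a_2(\Delta',\lambda(t_1)).
\end{aligned}
\end{equation}

\subsection{Placing the Clusters in a Closed Surface}

Proof of Theorem \ref{ThmSharp}: Since $g\ge3$, there is a differential $q^0$ that has a single zero, of order $m$, and is not a square \cite{MS93}. Its double cover is connected and unramified, and has odd homology of rank $2g-2$.

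STEP 1: COORDINATES NEAR $q^0$. By \cite[Proposition 3.1]{HM}, the family $P(z)dz^2$ is the universal deformation of $z^mdz^2$. So each $q$ near $q^0$ equals $P(z)dz^2$ on a fixed disk $D$, where the coordinate $z$ and the coefficients $a_k$ depend holomorphically on $q$.

Fix a point $z_*\in\partial D$. Let $u_1,\dots,u_{2g-2}$ be the periods of $\omega$ on cycles outside $D$ that form a basis of the odd homology for $q^0$. Let $u_0$ be the integral of $\omega$ along an arc outside $D$ joining the two lifts of $z_*$.

The $6g-6$ functions $(a,u)$ are local coordinates on $QD(\TT_g)$. Indeed, take a tangent vector at $q^0$ with $\dot a=0$, and trivialize the family of surfaces so that $z$ is fixed on $D$. Then $\dot\omega$ is a closed odd form that vanishes over $D$. If also $\dot u=0$, then $\dot\omega=df$, where $f$ is odd and vanishes over $D$. The vector field $f/\omega$ then shows that the deformation is trivial.

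We use such coordinates at each point $q^0_{\lambda(t)}$, $0\le t\le T$, continuing all choices in $t$.

STEP 2: THE TWO GEODESICS. Suppose that $|a_k|\le C\rho^k$ for all $k$, with $\rho$ small. Join a root $z_1$ to $z_*$ by a path that is radial outside a disk of radius $C\rho$ and has length $O(\rho)$ inside it. Then
$$\Pi_0=u_0+2\int_{z_1}^{z_*}\sqrt P\,dz$$
is the period of a closed curve in $\hat X$. For $|z|\ge C\rho$, expand $\sqrt P=\sum b_kz^{m/2-k}$. Here $|b_k|\le(C\rho)^k$, and $b_k$ is a polynomial in $a_2,\dots,a_k$. Integrating term by term gives
\begin{equation}\label{EqPi}
\Pi_0=u_0+\Phi(a_2,\dots,a_{m/2})+O\big(\rho^N\log(1/\rho)\big),
\end{equation}
where $\Phi=2\sum_{k<N}b_kz_*^{N-k}/(N-k)$ is a fixed polynomial.

Define $q$ near $q^0$ by setting $a_k=\rho^ka_k(\Delta,i)$, and giving $\Pi_0,u_1,\dots,u_{2g-2}$ the values that they have at $q^0$. Define $q'$ in the same way from $\Delta'$. Put $\gamma(t)=\pr(q_{\lambda(t)})$ and $\gamma'(t)=\pr(q'_{\lambda(t)})$. For small $\rho$, these segments lie in a fixed compact set.

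Periods transform linearly under the change of flat coordinates. So $q_{\lambda(t)}$ and $q'_{\lambda(t)}$ have the same $\Pi_0,u_1,\dots,u_{2g-2}$ for every $t$. By (i) and continuity in $t$, their coefficients are $\rho^ka_k(\Delta,\lambda(t))$ and $\rho^ka_k(\Delta',\lambda(t))$.

STEP 3: THE ENDPOINTS. Let $t=0$ or $T$. By (\ref{EqTwo}), the coefficients with $k\le m/2$ agree, and the others are $O(\rho^N)$. By (\ref{EqPi}), the values of $u_0$ differ by $O(\rho^N\log(1/\rho))$. The projection $\pr$ is holomorphic in $(a,u)$, so
$$\dT(\gamma(t),\gamma'(t))\le\epsilon:=C\rho^N\log(1/\rho).$$

STEP 4: THE MIDDLE. At $t=t_1$, by (\ref{EqTwo}) and (\ref{EqPi}), the coordinates of the two differentials differ by $\rho^2W+O(\rho^3)$. Here $W$ is a fixed vector with $\dot a_2\ne0$, with $\dot a_k=0$ for $k>2$, and with $\dot u_j=0$ for $j\ge1$.

We claim that $D\pr(W)\ne0$ at $q^0_{\lambda(t_1)}$. Otherwise $W$ is a holomorphic quadratic differential $\phi$ on the same surface. On $D$, it is the sum of $\dot a_2z^{m-2}dz^2$ and a Lie derivative of $z^mdz^2$ along a holomorphic vector field. So it vanishes to order exactly $m-2\geq m/2$. Then $\phi/2\omega$ is a nonzero odd holomorphic form on the double cover. Its periods $\dot u_j$ all vanish, which is impossible.

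Hence, for small $\rho$ and constants $c,c'>0$,
$$\dT(\gamma(t_1),\gamma'(t_1))\ge c\rho^2\ge c'\big(\epsilon/\log(1/\epsilon)\big)^{2/N}.$$
Finally, if $\gamma'(t')$ is at distance $R$ from $\gamma(t_1)$, then $|t'-t_1|\le R+\epsilon$. So $\dT(\gamma(t_1),\gamma'(t_1))\le2R+\epsilon$, and the same lower bound holds for $R$ with a smaller constant. $\Box$

\appendix

\section{The Leading Coefficient of a Cluster}

Proof of Lemma \ref{LemVisible}: Suppose that $\dot a_2(\lambda)=0$ for all $\lambda$. We show that the deformation of $\Delta$ preserves the direction of every segment between vertices. It is then an infinitesimal dilation. Scaling the polygon by $\rho^N$ scales $a_2$ by $\rho^2$, and $a_2(\Delta,i)\ne0$. So the deformation is zero, as required.

Choose a segment, and label the vertices so that it is $[z_2,z_1]$. Let $x_k+iy_k$ be the vector $[z_2,z_k]$ in $\Delta$. Its period for $P=P_{\Delta,\lambda}$ has derivative $\dot x_k+\lambda\dot y_k$. We also write $z_k$ for the corresponding root of $P$.

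STEP 1: A FORMULA FOR $\dot a_2$. The segments $[z_2,z_k]$ form a star. On its complement in $\cc$, the functions $\sqrt P$ and $H(z)=\int_\infty^zdz/\sqrt P$ are single valued. Put $\dot\omega=\dot P\,dz/(2\sqrt P)$. The expansions at infinity show that the integral of $H\dot\omega$ over a large circle is a fixed nonzero multiple of $\dot a_2$.

Shrink the circle onto the star. Across the edge ending at $z_k$, the form $\dot\omega$ changes sign, and the two boundary values of $H$ sum to $2H(z_k)$. Since $\dot a_2=0$, we get
\begin{equation}\label{EqStar}
\sum_{k\ne2}\pm H(z_k)(\dot x_k+\lambda\dot y_k)=0.
\end{equation}

STEP 2: A DEGENERATION. Let $\lambda$ tend to the real number $\lambda_*=-x_1/y_1$. The flat distance from $z_1$ to $z_2$ tends to $0$. All other distances between vertices have finite positive limits. By (iii), along a subsequence $P$ converges to a polynomial with a double root $z_1=z_2$ and all other roots simple.

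We compute $H(z_k)$ along the flat ray from $z_k$ that bisects the exterior angle. This ray makes an angle at least $\pi$ with every segment to another vertex. So at arc length $u$, the nearest zero is $z_k$, at distance $u$. Along the ray, $|dz/\sqrt P|=du/|P|$.

Let $s$ be the distance in the $z$-plane from $z$ to the nearest root. Integrating along the straight segment to that root gives $u\le Cs|P(z)|^{1/2}$. For $s\le1$ this yields $s\ge u^{2/3}/C$. For $s\ge1$ it yields $|P|\ge u^{m/N}/C$, and $m/N>1$. So the part of any ray with $u$ bounded below contributes a bounded amount to $H$. For $k\ge3$ we have $|P|\ge s/C\ge u^{2/3}/C$ near $z_k$. Thus $H(z_k)$ stays bounded.

For $k=1$, write $P=(z-z_1)(z-z_2)Q$, where $Q$ is bounded away from $0$ on a small fixed disk about the double root. Consider the ray until it first leaves this disk. Replacing $Q(z)$ by $Q(z_1)$ changes the integral by at most
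$$C\int\frac{|z-z_1|}{|P|}\,du\le C\int\frac{du}{s}\le C\int u^{-2/3}du\le C.$$
The remaining integral, up to the exit point $z$, is
$$\pm Q(z_1)^{-1/2}\,\mathrm{arccosh}\left(\frac{2z-z_1-z_2}{z_1-z_2}\right).$$
On every branch its absolute value tends to infinity. Thus $|H(z_1)|\to\infty$.

By (\ref{EqStar}), $\dot x_1+\lambda_*\dot y_1=0$. This says that $(\dot x_1,\dot y_1)$ is parallel to $(x_1,y_1)$. $\Box$

\end{document}
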